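\documentclass[10pt]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\pfstep}[1]{\par\vspace{.5em}\noindent{\it #1.}}
\newcommand{\R}{\mathbb R}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\one}{\mathbf 1}
\newcommand{\ls}{\lesssim}
\newcommand{\ep}{\epsilon}
\newcommand{\ab}{\bar a}
\newcommand{\T}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\Gn}{\bar\Gamma_{\mathrm{near}}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\title{Stability of vacuum for the Landau equation\\ in critical Lebesgue spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
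\maketitle

\begin{abstract}
We study the inhomogeneous Landau equation on $\R^3$ for $\gamma\in(-2,0)$. Luk obtained global solutions for data that are small in a Gaussian-weighted Sobolev norm of high order. We show that smallness in a polynomially weighted weak $L^p_{x,v}$ norm suffices, for every $p$ above the scaling exponent $p_\gamma=\max\{3,\frac3{2+\gamma}\}$. The critical value $p=p_\gamma$ is also allowed when $\gamma\notin[-1,-\frac23]$. The smallness threshold depends only on $\gamma$ and $p$. The same statement for any $p<p_\gamma$ would imply global existence for large data.

The main new tool is a dispersive estimate for the level sets of the solution which needs neither an upper nor a lower bound on the diffusion matrix. It combines compensated integrability with a count of the encounters between pairs of trajectories.
\end{abstract}

\section{Introduction}

Let $f(t,x,v)\ge0$, with $t\geq 0$ and $x,v\in\R^3$, solve the Landau equation
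\begin{equation}\label{Landau}
\partial_tf+v\cdot\nabla_xf=Q(f,f):=\ab:\nabla_v^2f+\bar cf,\qquad f|_{t=0}=f_{\rm in}.
\end{equation}
The coefficients are the following convolutions in $v$:
\[
\ab=a*f,\quad a(z)=|z|^{\gamma+2}\Big(\mathrm{Id}-\frac{z\otimes z}{|z|^2}\Big),\qquad \bar c=c_\gamma|\cdot|^\gamma*f,\quad c_\gamma=2(3+\gamma).
\]
Throughout, the potential is moderately soft, that is, $\gamma\in(-2,0)$.

Luk \cite{Luk} proved that the vacuum is stable in this range. He requires $f_{\rm in}$ to be small, with a Gaussian weight in $v$ and a polynomial weight in $x$, together with at least $14$ derivatives. The number of derivatives diverges as $\gamma\to-2$ or $\gamma\to0$. We ask how weak the smallness assumption can be made.

A limit is set by the two scaling symmetries
\begin{equation}\label{scaling}
f\mapsto\alpha f(\alpha t,\alpha x,v),\qquad f\mapsto\alpha^{2+\gamma}f(t/\alpha,x,\alpha v).
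\end{equation}
They multiply the $L^p_{x,v}$ norm of the data by $\alpha^{1-3/p}$ and $\alpha^{2+\gamma-3/p}$ respectively. Hence the critical exponent for localized data is
\[
p_\gamma:=\max\Big\{3,\frac3{2+\gamma}\Big\}.
\]
Our main theorem goes down to this exponent. Write $\|h\|_{p,\infty}=\sup_{\lambda>0}\lambda|\{|h|>\lambda\}|^{1/p}$ for the weak $L^p(\R^6)$ quasi-norm, which is at most $\|h\|_{L^p}$, and set
\begin{equation}\label{Z}
\jb{x,v}=(1+|x|^2+|v|^2)^{\frac12},\qquad Z(t,x,v)=\jb{x-tv,v}.
\end{equation}
Classical and weak solutions are defined in Section~\ref{sec:notation}.

\begin{theorem}\label{thm:main}
Let $\gamma\in(-2,0)$ and $p\in[p_\gamma,\infty)$, with $p>p_\gamma$ if $\gamma\in[-1,-\frac23]$. There are $\ep_0,C>0$, depending only on $\gamma$ and $p$, with the following property. Let $f_{\rm in}\ge0$ be continuous, let $\jb{x,v}^{13}f_{\rm in}$ be bounded, and assume
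\begin{equation}\label{small}
\ep:=\|\jb{x,v}^{10}f_{\rm in}\|_{p,\infty}\le\ep_0 .
\end{equation}
Then \eqref{Landau} has a global classical solution, and for all $t\ge0$
\begin{equation}\label{main.bounds}
\|Z^{10}f(t)\|_{p,\infty}\le C\ep,\qquad \|Z^{10}f(t)\|_{L^\infty}\le4\|\jb{x,v}^{10}f_{\rm in}\|_{L^\infty}.
\end{equation}
If $\jb v^\ell f_{\rm in}$ is bounded for every $\ell$, this solution is $C^\infty$ for $t>0$. Moreover, every classical solution with data $f_{\rm in}$ obeys \eqref{main.bounds} on its interval of existence.
\end{theorem}

Continuity and boundedness are qualitative assumptions here. No derivative of $f_{\rm in}$ is needed, and $\ep_0$ is independent of the amplitude of $f_{\rm in}$. We can therefore pass to unbounded data.

\begin{corollary}\label{cor:weak}
Let $\gamma,p$ be as in Theorem~\ref{thm:main}. After adjusting $\ep_0$ and $C$, every measurable $f_{\rm in}\ge0$ satisfying \eqref{small} gives rise to a global weak solution with $\|Z^{10}f(t)\|_{p,\infty}\le C\ep$ for almost every $t$.
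\end{corollary}

This covers small localized multiples of the scale-invariant singularities $|v|^{-2-\gamma}$ when $\gamma<-1$, and $|x|^{-1}$ when $\gamma>-\frac23$. Below $p_\gamma$, smallness is no restriction at all.

\begin{proposition}\label{prop:sharp}
Suppose that the existence statement of Theorem~\ref{thm:main} holds for some $p\in[1,p_\gamma)$. Then every continuous, compactly supported $f_{\rm in}\ge0$, of any size, gives rise to a global classical solution.
\end{proposition}

\begin{remark}[What is not proved]
We do not reach the endpoint $p=3$ for $\gamma\in[-1,-\frac23]$; see the two losses in Proposition~\ref{prop:disp}. Also, unlike \cite{Luk}, we make no uniqueness claim. Our data are rough and vanish at spatial infinity, so the uniqueness theorems of \cite{HST1,HST2} do not apply in general.
\end{remark}

The solutions disperse at the rate of free transport, and they scatter in a weak topology. Let $f^\sharp(t,x,v)=f(t,x+tv,v)$.

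\begin{theorem}\label{thm:asymptotics}
Let $f$ be the solution in Theorem~\ref{thm:main} and $A=\|\jb{x,v}^{10}f_{\rm in}\|_{L^\infty}$. Then $\int\jb v^2f\ud v\le CA\jb t^{-3}$. Furthermore, there is a function $f^\sharp_\infty$ with $0\le f_\infty^\sharp\le4A\jb{x,v}^{-10}$ such that
\[
\Big|\int(f^\sharp(t)-f^\sharp_\infty)\varphi\ud x\ud v\Big|\le C\ep A\jb t^{-2-\gamma}\|\varphi\|_{C^2}\qquad\text{for all }\varphi\in C^2_c(\R^6).
\]
\end{theorem}

We describe the argument in \textbf{Section~\ref{sec:method}}, the literature in \textbf{Section~\ref{sec:related}}, and the plan of the paper in \textbf{Section~\ref{sec:outline}}.

\subsection{Method of proof}\label{sec:method}

\subsubsection{Reduction to level sets}
A projective change of variables makes the time interval finite. We then perform energy estimates on the level sets $E_\lambda=\{Z^{10}f>\lambda\}$. A particle with velocity $v_*$ induces diffusion on the spheres centered at $v_*$. On a sphere that contains only a small portion of $E_\lambda$, this diffusion dominates the reaction term. The other spheres contribute a Riesz energy of $E_\lambda$ in the velocity variable, which has to be controlled by dispersion.

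\subsubsection{A dispersive estimate with a rough flux}
Let $0\le G\le1$ solve the free transport equation and have mass $N$. Then
\begin{equation}\label{free}
\int_{|v-v_*|\le r}G(t,x,v)G(t,x,v_*)\ud v\ud v_*\ud x\ud t\ls rN^{\frac43}.
\end{equation}
To reach $p_\gamma$ we need \eqref{free}, with almost no loss, when $G$ is a smoothed indicator function of $E_\lambda$. The diffusion is not a perturbation in this problem. Indeed \eqref{small} gives no pointwise bound on $\ab$, and even a bounded $\ab$ acts at the rate $r^{-2}$ on the velocity scale $r$.

We represent $G$ by curves and cut each curve whenever its velocity has varied by $r$. Serre's compensated integrability \cite{Se} gives \eqref{free} for a family of such segments, so the task is to count segments. The dissipation controls the flux in $v$ only in an $\ell^2$ sense over velocity cubes. This suffices where few velocities meet at one point of spacetime. The crowded regions are handled by a different observation: two curves cannot meet twice unless their relative velocity changes substantially. The two bounds balance exactly at the power $N^{4/3}$.

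\subsubsection{Pointwise bounds}
The same level set inequalities close a De Giorgi iteration whose smallness condition is the weak $L^p$ bound. This gives the second estimate in \eqref{main.bounds}, which allows us to continue the solution.

\subsection{Related works}\label{sec:related}

\textbf{Stability of vacuum.} For the cutoff Boltzmann equation the subject begins with Illner--Shinbrot \cite{IS}. After \cite{Luk}, Chaturvedi treated the Landau equation with hard potentials \cite{Ch1} and the non-cutoff Boltzmann equation with moderately soft potentials \cite{Ch2}, also in Sobolev spaces of high order. For $\gamma\le-2$ collisions remain important for all time. See Chaturvedi--Luk \cite{CL} for the linear theory around traveling Maxwellians, and Li \cite{Li} for small data that are analytic in $v$ and Gaussian in $x$.

\textbf{Critical spaces.} For the cutoff Boltzmann equation there are small data results in critical spaces; see \cite{Ar,HJ,CSZ} and the recent preprint \cite{soft}. That equation is semilinear, so estimates for free transport can be used through Duhamel's formula. This route is not available for \eqref{Landau}.

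\textbf{Tools.} We use the local theory of Henderson--Snelson--Tarfulea \cite{HST2}. Weights in $x-tv$ are central in \cite{IS,Luk}. The projective change of variables is classical in gas dynamics \cite{Se0}, and it corresponds to the leaf variables of \cite{Li}. The good sign produced by polynomial weights at large velocities is well known; see \cite{CM}. Absorbing the reaction term into the diffusion is in the spirit of the $\varepsilon$-Poincar\'e inequality of Gualdani--Guillen \cite{GG}. De Giorgi's method was applied to the inhomogeneous Landau equation, under ellipticity bounds, in \cite{GIMV}. Our curves come from an elementary form of the superposition principle \cite{AC}, and the count of intersecting tubes follows the idea of C\'ordoba's argument \cite{Co}.

\subsection{Outline of the paper}\label{sec:outline}
\textbf{Sections~\ref{sec:notation}} and \textbf{\ref{sec:local}} contain conventions and the local theory. The bootstrap is set up in \textbf{Section~\ref{sec:bootstrap}}, and the coefficients are studied in \textbf{Section~\ref{sec:coeff}}. The dispersive estimate is proved in \textbf{Section~\ref{sec:disp}} and used in \textbf{Section~\ref{sec:EE}} to close the bootstrap. \textbf{Sections~\ref{sec:everything}} and \textbf{\ref{sec:long}} derive the results stated above.

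\section{Notations}\label{sec:notation}

We write $\T=\partial_t+v\cdot\nabla_x$, $\jb\cdot=(1+|\cdot|^2)^{1/2}$ and $z=v-v_*$. A subscript $*$ means evaluation at $v_*$, with the same time and position. The symbols $\nabla$ and $\dv$ refer to $v$. Implicit constants depend only on $\gamma$ and $p$, and on the parameter $\eta$ in statements that involve it. Omitted measures are Lebesgue measure in all remaining variables.

A \emph{classical solution} on $[0,T_*)$ is a continuous $f\ge0$ such that $\jb v^{10}f$ is bounded on $[0,T]\times\R^6$ for each $T<T_*$, the derivatives $\nabla f,\nabla^2f,\T f$ are continuous for $t>0$, and \eqref{Landau} holds pointwise. We have $\dv a=-2|z|^\gamma z$ and $\dv\dv a=-c_\gamma|z|^\gamma$. Hence a classical solution satisfies
\begin{equation}\label{weak}
\int f\big(\T\varphi+\ab:\nabla^2\varphi+2\dv\ab\cdot\nabla\varphi\big)+\int f_{\rm in}\,\varphi|_{t=0}=0\qquad\text{for all }\varphi\in C_c^\infty([0,T_*)\times\R^6).
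\end{equation}
A \emph{weak solution} is an $f\ge0$ with $f,\ab,\dv\ab\in L^2_{\rm loc}$ that satisfies \eqref{weak}.

Completing the square in \eqref{Z} gives
\begin{equation}\label{w}
Z^2=1+\jb t^{-2}|x|^2+|w|^2,\qquad w:=\jb tv-\jb t^{-1}tx .
\end{equation}
In particular $\T Z=0$, $|\nabla Z|\le\jb t$ and $\jb t|z|=|w-w_*|\le Z+Z_*$.

\section{Local existence}\label{sec:local}

We need the following special case of the existence theorem and the continuation criterion in \cite{HST2}. The lower bound on some ball that is assumed there is automatic for continuous data that are not identically zero.

\begin{theorem}[Henderson--Snelson--Tarfulea \cite{HST2}]\label{thm:local}
Let $f_{\rm in}\ge0$ be continuous with $\jb v^{10}f_{\rm in}$ bounded. Then there is a classical solution on an interval $[0,T_*)$, where either $T_*=\infty$ or $\jb v^{10}f$ is unbounded on $[0,T_*)\times\R^6$. If $\jb v^\ell f_{\rm in}$ is bounded for all $\ell$, the solution is $C^\infty$ for $t>0$.
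\end{theorem}

\begin{lemma}\label{lem:decay}
Let $f$ be a classical solution on $[0,T_*)$ with $f_{\rm in}\le A'\jb{x,v}^{-13}$. Then $Z^{13}f$ is bounded on $[0,T]\times\R^6$ for each $T<T_*$.
\end{lemma}
\begin{proof}
On $[0,T]$ we have $|\ab|\le C_T\jb v^2\le C_TZ^2$ and $\bar c\le C_T$. So for some $L$ independent of $\varsigma>0$, the function $\Psi=e^{Lt}(A'Z^{-13}+\varsigma Z^2)$ satisfies $\T\Psi>\ab:\nabla^2\Psi+\bar c\Psi$. We have $f<\Psi$ at $t=0$ and outside a compact set. At a first point of contact we would have $\T(f-\Psi)\ge0$ and $\nabla^2(f-\Psi)\le0$, which is impossible. Now let $\varsigma\to0$.
\end{proof}

\section{Bootstrap assumption and the bootstrap theorem}\label{sec:bootstrap}

\subsection{Preliminaries}\label{sec:prelim}

For $t\ge1$ put
\begin{equation}\label{proj}
s=-1/t,\qquad x'=x/t,\qquad v'=tv-x,\qquad f'(s,x',v')=f(t,x,v).
\end{equation}
The map $(x,v)\mapsto(x',v')$ preserves measure. It also preserves the weight, $Z(s,x',v')=Z(t,x,v)$, because $x'-sv'=v$. Finally $\T f=t^{-2}(\partial_s+v'\cdot\nabla_{x'})f'$ and $Q(f,f)=t^{-3-\gamma}Q(f',f')$. Thus $f'$ solves the Landau equation with the factor $|s|^{1+\gamma}$ in front of $Q$.

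Let $\nu=3/p$, so that $\nu\le\min\{1,2+\gamma\}$. Both $0<t\le1$ and $t\ge1$ are then covered by the problem
\begin{equation}\label{model}
\T f=\kappa(s)Q(f,f)\quad\text{on }I\times\R^6,\qquad I=[s_0,s_1]\subset[-1,1]\setminus\{0\},\qquad0<\kappa\le|s|^{\nu-1},
\end{equation}
where $\kappa$ is continuous and time is now called $s$. \textbf{In Sections~\ref{sec:bootstrap}, \ref{sec:coeff} and \ref{sec:EE}, $f\geq0$ is a solution of \eqref{model} such that $f,\nabla f,\nabla^2f,\T f$ are continuous and $Z^{13}f$ is bounded.}

Set $h=Z^{10}f$. A direct computation gives
\[
\T h=\kappa\big(\dv(\ab\nabla h)+\bar b\cdot\nabla h+\bar qh\big).
\]
Here a bar denotes integration against $f_*\ud v_*$, and
\[
b=2|z|^\gamma z-20\,a(z)\nabla Z/Z,\qquad q=Z^{10}a(z):\nabla^2Z^{-10}+c_\gamma|z|^\gamma .
\]
Therefore, for $\beta\in C^2$,
\begin{equation}\label{renorm}
\T\beta(h)=\kappa\Big(\dv\big(\ab\nabla\beta(h)+\bar b\beta(h)\big)-\beta''(h)\,\ab\nabla h\cdot\nabla h+\bar qh\beta'(h)-(\dv\bar b)\beta(h)\Big).
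\end{equation}

\subsection{The bootstrap assumption}

Let $K$ be the constant of Lemma~\ref{lem:coeff} below, and define
\[
\Gamma=|z|^\gamma\Big(1+\frac{Z_*^2}{Z^2}\Big),\qquad\bar\Gamma=\int\Gamma f_*\ud v_*,\qquad\Gn=\int_{Z\le KZ_*}\Gamma f_*\ud v_* .
\]
For $\lambda>0$ let $E_\lambda=\{h>\lambda\}\subset I\times\R^6$. This is a bounded set, with time slices $E_\lambda(s)$. The energy and the error at level $\lambda$ are
\begin{align*}
N(\lambda)&=\sup_{s\in I}|E_\lambda(s)|+\frac1{\lambda^2}\int_{\{\lambda<h<2\lambda\}}\kappa\,\ab\nabla h\cdot\nabla h+\frac1\lambda\int_{E_\lambda}\kappa\bar\Gamma h,\\
P(\lambda)&=\frac1\lambda\int_{E_\lambda}\kappa\,\Gn h .
\end{align*}

\begin{theorem}[Bootstrap theorem]\label{thm:BA}
There is $\ep_1(\gamma,p)>0$ such that the following holds for $0<\ep\le\ep_1$. Suppose that $\|h(s_0)\|_{p,\infty}\le\ep$ and
\begin{equation}\label{BA}
\sup_{\lambda>0}\lambda^pP(\lambda)\le\ep^p .
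\end{equation}
Then
\[
\sup_{\lambda>0}\lambda^pP(\lambda)\le\tfrac12\ep^p,\qquad\sup_{\lambda>0}\lambda^pN(\lambda)\ls\ep^p,\qquad\sup_{I\times\R^6}h\le2\sup_{\R^6}h(s_0).
\]
\end{theorem}

\section{Estimates for the coefficients}\label{sec:coeff}

\subsection{Pointwise bounds}

\begin{lemma}\label{lem:coeff}
We have
\[
|q|+|\dv b|+|z|^{2+\gamma}Z^{-2}\ls\Gamma,\qquad|b|\ls|z|^{1+\frac\gamma2}\Gamma^{\frac12}.
\]
There is an absolute constant $K\ge1$ such that $q\le-\Gamma$ and $\dv b\ge0$ whenever $Z>KZ_*$.
\end{lemma}
\begin{proof}
Let $w$ be as in \eqref{w}, let $\zeta=w-w_*=\jb sz$, and let $w^\perp$ be the component of $w$ orthogonal to $z$. Using $\nabla Z=\jb sw/Z$, $\operatorname{tr}a=2|z|^{2+\gamma}$ and $\dv a=-2|z|^\gamma z$, we find
\[
q=|z|^\gamma\Big(c_\gamma-20\frac{|\zeta|^2}{Z^2}+120\frac{|\zeta|^2|w^\perp|^2}{Z^4}\Big),\qquad
\dv b=|z|^\gamma\Big(c_\gamma+40\frac{\zeta\cdot w_*}{Z^2}+40\frac{|\zeta|^2|w^\perp|^2}{Z^4}\Big).
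\]
Since $w^\perp=w_*^\perp$, we have $|w^\perp|\le\min\{Z,Z_*\}$. Together with $|z|\le|\zeta|\le Z+Z_*$, this gives the first two bounds. If $Z>KZ_*$, then \eqref{w} shows that $|\zeta|/Z=1+O(K^{-1})$. The two brackets then equal $c_\gamma-20+O(K^{-1})$ and $c_\gamma+O(K^{-1})$. It remains to note that $2<c_\gamma<6$ and that $\Gamma\le2|z|^\gamma$ in this region.
\end{proof}

\subsection{Inequalities on spheres}

Fix $v_*$, and let $S_\varrho$ be the sphere with center $v_*$ and radius $\varrho$. If $\nabla_S$ denotes the tangential gradient, then
\begin{equation}\label{polar}
\int a(z)\nabla g\cdot\nabla g\ud v=\int_0^\infty\varrho^{2+\gamma}\int_{S_\varrho}|\nabla_Sg|^2\ud S\ud\varrho .
\end{equation}
Write $M_\varrho g(v_*)$ for the average of $g$ over $S_\varrho$.

\begin{lemma}\label{lem:FK}
Let $E\subset\R^3$ be a Borel set and let $g\in C^1$ satisfy $0\le g\le\one_E$ on $S_\varrho$. For $0<\delta\le1$,
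\begin{equation}\label{FK}
M_\varrho(g^2)(v_*)\ls\delta\int_{S_\varrho}|\nabla_Sg|^2\ud S+\delta^{-2}\big(M_\varrho\one_E(v_*)\big)^3 .
\end{equation}
Moreover, for $\gamma_0\in(-2,0)$,
\begin{equation}\label{means}
\int_0^\infty\varrho^{2+\gamma_0}\|M_\varrho\one_E\|_{L^3}^3\ud\varrho\ls_{\gamma_0}\int_{E\times E}|z|^{\gamma_0}\ud v\ud v_* .
\end{equation}
\end{lemma}
\begin{proof}
Let $e=M_\varrho\one_E(v_*)$. If $e\le\delta/2$, the Faber--Krahn inequality on the sphere gives $M_\varrho(g^2)\ls e\int|\nabla_Sg|^2$. Otherwise $M_\varrho(g^2)\le e\le4\delta^{-2}e^3$. This proves \eqref{FK}.

The Fourier multiplier of $M_\varrho$ is $\sin(\varrho|\xi|)/(\varrho|\xi|)$. The embeddings $L^{3/2}\subset\dot H^{-1/2}$ and $\dot H^{1/2}\subset L^3$ thus give $\|M_\varrho u\|_{L^3}\ls\varrho^{-1}\|u\|_{L^{3/2}}$. Tile $\R^3$ by cubes $Q$ of side $\varrho$. The supports of the functions $M_\varrho\one_{E\cap Q}$ have bounded overlap, so
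\[
\|M_\varrho\one_E\|_{L^3}^3\ls\varrho^{-3}\sum_Q|E\cap Q|^2\le\varrho^{-3}\int_{E\times E}\one_{|z|\le2\varrho}.
\]
Integration in $\varrho$ gives \eqref{means}.
\end{proof}

For $R>0$, $\eta\in(0,1]$ and a Borel function $U\ge0$ on $\R^3$, define
\[
[U]=\sup_S\Big(R^\eta\int_SU^{2+\eta}\ud S\Big)^{\frac1{2+\eta}},
\]
where $S$ runs over all spheres in $\R^3$. The part of a sphere inside a ball of radius $r$ has area at most $4\pi r^2$. Hence, for balls $B(u_i,3r)$ with bounded overlap and numbers $\alpha_i\geq0$,
\begin{equation}\label{U}
\Big[\frac1r\sum_i\alpha_i\one_{B(u_i,3r)}\Big]\ls\Big(\frac Rr\Big)^{\frac\eta{2+\eta}}\|\alpha\|_{\ell^{2+\eta}},\qquad
\Big[\frac1{r+|\cdot-u|}\Big]\ls\Big(\frac Rr\Big)^{\frac\eta{2+\eta}},\qquad[\one_{B(0,2R)}]\ls R.
\end{equation}

\begin{lemma}\label{lem:trace}
If $g\in C^1(\R^3)$ is supported in $\{|v|\le4R\}$, then for every $v_*$
\[
\int|z|^{2+\gamma}U^2g^2\ud v\ls[U]^2\int\big(a(z)\nabla g\cdot\nabla g+|z|^\gamma g^2\big)\ud v .
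\]
\end{lemma}
\begin{proof}
Let $m=2(2+\eta)/\eta$. H\"older's inequality gives $\int_{S_\varrho}U^2g^2\le[U]^2R^{-4/m}\|g\|^2_{L^m(S_\varrho)}$. We claim that
\[
R^{-4/m}\|g\|_{L^m(S_\varrho)}^2\ls\int_{S_\varrho}\big(|\nabla_Sg|^2+\varrho^{-2}g^2\big)\ud S .
\]
For $\varrho\le100R$ this follows from the rescaled embedding $H^1(\mathbb S^2)\subset L^m(\mathbb S^2)$. For $\varrho>100R$, the support of $g|_{S_\varrho}$ lies in a cap which is uniformly bi-Lipschitz to a disc of radius $R$, and we use $H^1_0\subset L^m$ on that disc. Multiply by $\varrho^{2+\gamma}$, integrate, and use \eqref{polar}.
\end{proof}

\section{The dispersive estimate}\label{sec:disp}

This section does not use the Landau equation. For $r>0$, tile velocity space by the cubes $Q=u+[0,r)^3$, $u\in r\mathbb Z^3$. For a function $F$ on $I\times\R^6$ define the seminorm
\[
\|F\|_r^2=\sum_Q\int_I\int_{\R^3}\Big(\int_QF\ud v\Big)^2\ud x\ud s .
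\]

\begin{proposition}\label{prop:disp}
Let $I$ be a compact interval, $R,N>0$ and $\eta\in(0,1]$. Let $G,J,\mu$ be integrable and compactly supported in $I\times\R^3\times\{|v|\le R\}$. Suppose that $0\le G\le1$ and that
\[
\T G+\dv J=\mu
\]
in the sense of distributions for $s$ in the interior of $I$. Assume that
\begin{equation}\label{hyp}
\sup_s\|G(s)\|_{L^1}+\|\mu\|_{L^1}\le N,\qquad\int|J|U\le N\sup_{s,x}\,[U(s,x,\cdot)]\quad\text{for all Borel }U\ge0 .
\end{equation}
Then for $0<r\le R$,
\begin{equation}\label{disp1}
\|G\|_r^2\ls rN^{\frac43}\Big(\frac Rr\Big)^\eta\log^2\big(2+|I|R^2N^{-\frac13}\big).
\end{equation}
If $\eta=1$, we also have
\begin{equation}\label{disp2}
\|G\|_r^2\ls rN^{\frac43}\Big(\frac Rr\Big)^{\frac13}.
\end{equation}
\end{proposition}

\subsection{Compensated integrability}

Let $\mathsf A\in L^1\cap L^\infty(\R^4)$ take values in the symmetric positive semi-definite $4\times4$ matrices, and suppose that its row-wise divergence is a finite measure. Serre's inequality states that
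\begin{equation}\label{Serre}
\int_{\R^4}(\det\mathsf A)^{\frac13}\ls\|\operatorname{Div}\mathsf A\|_{\mathcal M}^{\frac43}.
\end{equation}
For compactly supported $\mathsf A$ this is contained in \cite[Theorem~2.3]{Se}. The general case follows by cutting off at radius $L\to\infty$, which adds $O(L^{-1}\|\mathsf A\|_{L^1})$ to the mass of the divergence.

\begin{lemma}\label{lem:Serre}
Let $F\in L^1(\R\times\R^6)$ satisfy $0\le F\le2$ and vanish for $|v-u|>3r$. Put $\psi(v)=(1,\frac{v-u}r)\in\R^4$. If $\int\psi\,\T F\ud v$ is a measure on $\R\times\R^3$ of total mass at most $m$, then
\[
\int\Big(\int F\ud v\Big)^2\ud x\ud s\ls rm^{\frac43}.
\]
\end{lemma}
\begin{proof}
A Galilean transformation and the scaling $(x,v)\mapsto(x/r,v/r)$ reduce the claim to $u=0$, $r=1$. Let $\mathsf A=\int\psi\otimes\psi\,F\ud v$, so that $\operatorname{Div}\mathsf A=\int\psi\,\T F\ud v$. Let $\rho=\int F\ud v$ and let $\bar v$ be the mean velocity. Then
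\[
\det\mathsf A=\rho\det\int(v-\bar v)\otimes(v-\bar v)F\ud v\gtrsim\rho^6 .
\]
Indeed, a linear map of determinant one makes the last matrix scalar, and its trace is then $\gtrsim\rho^{5/3}$ because $F\le2$. Now apply \eqref{Serre}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:disp}}

The equation and \eqref{hyp} are preserved by averaging over translations in $(s,x)$ and over Galilean boosts. We may thus assume that $G,J,\mu$ are smooth and compactly supported in $\{|v|\le2R\}$. This shrinks $I$ by an arbitrarily small amount, and the general case is recovered by Fatou's lemma. Write $I=[s_0,s_1]$.

\pfstep{Step 1: Proof of \eqref{disp2}}
For $Q=u+[0,r)^3$, take a cutoff $\chi_Q(v)$ equal to $1$ on $Q$ and supported in $B(u,3r)$, with $|\nabla\chi_Q|\le2/r$. Set
\[
m_Q(s)=\int\chi_QG\ud x\ud v,\qquad n_Q(s)=\int\one_{B(u,3r)}\Big(|\mu|+\frac2r|J|\Big)\ud x\ud v .
\]
Then $|m_Q'|\le n_Q$. Lemma~\ref{lem:Serre}, applied to $\one_{[s',s'']}\chi_QG$, bounds the contribution of $[s',s'']$ and $Q$ to $\|G\|_r^2$ by $Cr(m_Q(s')+\int_{s'}^{s''}n_Q)^{4/3}$.

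Fix $\varsigma>0$. Divide $I$ into finitely many consecutive intervals $[s',s'']$ such that $\int_{s'}^{s''}n_Q=\frac12(m_Q(s')+\varsigma)$, with $\le$ in place of $=$ for the last one. On each of them $m_Q+\varsigma$ varies by a factor of at most $3$. Summing over the intervals, letting $\varsigma\to0$, and summing over $Q$, we get
\[
\|G\|_r^2\ls r\sum_Q\Big(m_Q(s_1)^{\frac43}+\int_Im_Q^{\frac13}n_Q\ud s\Big).
\]
Since $\sum_Qm_Q\ls N$, the terms without $J$ are $\ls rN^{4/3}$. For the term with $J$, use \eqref{hyp} with $U=r^{-1}\sum_Qm_Q(s)^{1/3}\one_{B(u,3r)}$. For $\eta=1$, \eqref{U} gives $[U]\ls(R/r)^{1/3}N^{1/3}$. This proves \eqref{disp2}. The remaining steps prove \eqref{disp1}.

\pfstep{Step 2: Representation by curves}
The function $\widetilde G=G+\min\{1,N\}e^{-Z^2}$ solves the same equation as $G$. It satisfies $0<\widetilde G\le2$ and has mass $\ls N$. Let $\Phi_s$ be the flow on $\R^6$ of the smooth field $(v,J/\widetilde G)$, starting at time $s_0$. Put $\mathfrak m(s,\xi)=\widetilde G(s,\Phi_s\xi)\det D\Phi_s(\xi)$. Then $\partial_s\mathfrak m=\mu(s,\Phi_s\xi)\det D\Phi_s(\xi)$.

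A \emph{curve} $\omega$ consists of a point $\xi\in\R^6$, a number $\alpha>0$, and a connected component $I_\omega$ of $\{s\in I:\mathfrak m(s,\xi)>\alpha\}$. Its position and velocity are $(X,V)(s)=\Phi_s\xi$ for $s\in I_\omega$, so that $\dot X=V$. Let $\pi$ be the measure on curves given by $\mathrm d\xi\ud\alpha$ and counting of components.

Each component contains $s_0$ or begins at a time when $\mathfrak m=\alpha$. Since $\int\#\{s:\mathfrak m=\alpha\}\ud\alpha=\int|\partial_s\mathfrak m|\ud s$, the total mass of $\pi$ is $\ls N$. By construction, for every $s$ and every $\varphi\geq 0$,
\begin{equation}\label{marginal}
\int\one_{s\in I_\omega}\,\varphi(X(s),V(s))\ud\pi=\int\widetilde G(s)\varphi\ud x\ud v .
\end{equation}
Consequently,
\begin{equation}\label{variation}
\int\!\!\int_{I_\omega}|\dot V|\,U(s,X,V)\ud s\ud\pi=\int|J|U\le N\sup_{s,x}\,[U].
\end{equation}

\pfstep{Step 3: Segments}
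Cut each curve into consecutive \emph{segments} on which $\int|\dot V|\ud s=r$. Call these complete. At most one incomplete segment, with smaller variation, is left at the end. The \emph{weight} of a family of segments is the $\pi$-integral of the number of its members on each curve. As in \eqref{marginal}, a family has a phase space density $F$, and $F\le\widetilde G$.

If a family has weight $m$ and all its initial velocities lie in one cube $u+[0,r)^3$, then
\begin{equation}\label{family}
\int\Big(\int F\ud v\Big)^2\ud x\ud s\ls rm^{\frac43}.
\end{equation}
Indeed, on each segment $|V-u|\le3r$, and $\psi(V)$ has variation at most $1$. Integration by parts gives $|\int\psi(V)\frac{\mathrm d}{\mathrm ds}\varphi(s,X)\ud s|\ls\|\varphi\|_{L^\infty}$ on each segment, so Lemma~\ref{lem:Serre} applies.

The incomplete segments have weight $\ls N$. Grouping them by cubes and using \eqref{family}, we see that their density satisfies $\|F\|_r^2\ls rN^{4/3}$.

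By \eqref{variation} with $U=\one_{B(0,2R)}$, the complete segments have weight $\ls NR/r$. Let $\tau_0=N^{1/3}R^{-2}$. The density of the complete segments of duration at most $\tau_0$ therefore satisfies
\[
\|F\|_r^2\le2r^3\|F\|_{L^1}\ls r^3\tau_0NR/r\le rN^{\frac43}.
\]
Sort the other complete segments by their duration, which lies in $(\tau/2,\tau]$ for some $\tau=2^j\tau_0$, $j\geq1$. There are $\ls\log(2+|I|/\tau_0)$ nonempty classes. By the triangle inequality, it remains to prove that the density $F_\tau$ of one class obeys
\begin{equation}\label{class}
\|F_\tau\|_r^2\ls rN^{\frac43}(R/r)^\eta .
\end{equation}
From now on, ``segment'' means a segment of this class.

\pfstep{Step 4: Tubes}
For $i\in\mathbb Z$, $u\in r\mathbb Z^3$ and $y\in\tau r\mathbb Z^3$, define the spacetime tube
\[
B=\{(s,x):\ i\tau\le s\le(i+2)\tau,\ |x-y-(s-i\tau)u|\le5\tau r\},
\]
and write $u_B=u$. Tubes with the same $u_B$ have bounded overlap. Assign a segment to $B$ if, at its initial time $s$,
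\[
s\in[i\tau,(i+1)\tau),\qquad V\in u+[0,r)^3,\qquad X-(s-i\tau)u\in y+[0,\tau r)^3 .
\]
Along the whole segment we then have $(s,X)\in B$ and $|V-u_B|\le3r$. Let $m_B$ be the weight of the segments assigned to $B$, and discard the tubes with $m_B=0$. By \eqref{family} and bounded overlap,
\begin{equation}\label{tubes}
\|F_\tau\|_r^2\ls r\sum_Bm_B^{\frac43}.
\end{equation}
We measure how crowded $B$ is by $W_B=\sum_{B'\cap B\ne\emptyset}m_{B'}$. This sum includes tubes of all velocities.

\pfstep{Step 5: Counting encounters}
We claim that
\begin{equation}\label{pairs}
\sum_Bm_BW_B\ls N^2(R/r)^\eta .
\end{equation}
Call two segments \emph{partners} if their tubes intersect. Let $n(\omega,\omega')$ be the number of pairs of partners $(\sigma,\sigma')$ with $\sigma$ on $\omega$ and $\sigma'$ on $\omega'$. The left side of \eqref{pairs} equals $\iint n\ud\pi\ud\pi$. We will show that
\begin{equation}\label{encounter}
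n(\omega,\omega')\ls1+\mathcal V,\qquad\mathcal V:=\int_{I_\omega\cap I_{\omega'}}\frac{|\dot V|+|\dot V'|}{r+|V-V'|}\ud s .
\end{equation}
This implies \eqref{pairs}. Indeed, by \eqref{marginal} and \eqref{variation},
\[
\iint\mathcal V\ud\pi\ud\pi=2\int|J|U,\qquad U(s,v)=\int\frac{\widetilde G(s,x',v')}{r+|v-v'|}\ud x'\ud v',
\]
and $[U]\ls N(R/r)^\eta$ by Minkowski's inequality and \eqref{U}.

To prove \eqref{encounter}, associate with a segment $\sigma$ of $\omega$ with time index $i$ the window $[(i-2)\tau,(i+4)\tau]$. The window contains the time intervals of $\sigma$ and of all its partners. Segments last longer than $\tau/2$. Hence $\sigma$ has $O(1)$ partners on $\omega'$, and any given time lies in the windows of $O(1)$ segments of $\omega$.

Mark the endpoints of $I_\omega$ and $I_{\omega'}$. Mark also $O(\mathcal V)$ further times, which divide $I_\omega\cap I_{\omega'}$ into intervals each contributing at most $\frac1{20}$ to $\mathcal V$. Only $O(1+\mathcal V)$ segments of $\omega$ have a marked time in their window. Any other segment with a partner on $\omega'$ has its window inside one of these intervals, since the window meets both $I_\omega$ and $I_{\omega'}$. So it suffices to show that each such interval $I_0$ contains the windows of only $O(1)$ segments with partners.

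Assume there is at least one, and let $\Theta$ be the value of $r+|V-V'|$ at the left endpoint of $I_0$. The function $\log(r+|V-V'|)$ varies by at most $\frac1{20}$ on $I_0$. Therefore
\begin{equation}\label{Theta}
\int_{I_0}(|\dot V|+|\dot V'|)\ud s\le\Theta/10 .
\end{equation}
Since $I_0$ contains a complete segment, $r\le\Theta/10$. Let $e$ be the direction of $V-V'$ at the left endpoint. It follows that
\begin{equation}\label{separate}
\frac{\mathrm d}{\mathrm ds}(X-X')\cdot e\ge\tfrac45\Theta\qquad\text{on }I_0 .
\end{equation}
Now let $\sigma,\sigma'$ be partners, with the window of $\sigma$ inside $I_0$, and let $(\hat s,\hat x)$ belong to both tubes. Each curve lies in its tube during its segment. By \eqref{Theta}, throughout the window its velocity differs from that of the tube by $O(\Theta)$. Thus $X(\hat s)$ and $X'(\hat s)$ are both within $O(\tau\Theta)$ of $\hat x$. By \eqref{separate}, the times in $I_0$ at which $|X-X'|\ls\tau\Theta$ lie in a single interval of length $O(\tau)$. Only $O(1)$ windows meet that interval. This proves \eqref{encounter}.

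\pfstep{Step 6: Crowded and sparse tubes}
Call $B$ \emph{crowded} if $W_B>N^{2/3}m_B^{1/3}$, and \emph{sparse} otherwise. By \eqref{pairs},
\[
\sum_{B\text{ crowded}}m_B^{\frac43}\le N^{-\frac23}\sum_Bm_BW_B\ls N^{\frac43}(R/r)^\eta .
\]
For the sparse tubes, recall that the velocity varies by exactly $r$ on each segment. So \eqref{variation} gives
\[
\sum_{B\text{ sparse}}m_B^{\frac43}\le N\sup_{s,x}\,[U],\qquad U=\frac1r\sum_{B\text{ sparse}}m_B^{\frac13}\one_B(s,x)\one_{|v-u_B|\le3r}.
\]
Fix $(s,x)$. Let $\mathcal B$ be the set of sparse tubes through $(s,x)$, which we may assume nonempty, and let $W=\sum_{\mathcal B}m_B$. Each $B\in\mathcal B$ satisfies $W\le W_B\le N^{2/3}m_B^{1/3}$. Hence
\[
\sum_{B\in\mathcal B}m_B^{\frac23}\le\sum_{B\in\mathcal B}\frac{N^{2/3}m_B}W=N^{\frac23}.
\]
By \eqref{U} and $\ell^2\subset\ell^{2+\eta}$, we get $[U]\ls N^{1/3}(R/r)^\eta$. The sparse tubes therefore obey the same bound as the crowded ones. With \eqref{tubes}, this proves \eqref{class} and the proposition. \qed

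\section{Energy estimates}\label{sec:EE}

We return to \eqref{model}. Throughout this section,
\[
\frac\lambda2\le\lambda'<\lambda,\qquad\lambda''=\frac{\lambda+\lambda'}2,\qquad\theta=\frac{\lambda-\lambda'}\lambda,\qquad N'=\theta^{-2}N(\lambda').
\]

\subsection{Main energy estimate}

\begin{proposition}\label{prop:energy}
We have
\[
N(\lambda)\ls\theta^{-2}\Big(\frac1\lambda\int_{E_{\lambda'}(s_0)}h(s_0)\ud x\ud v+P(\lambda')\Big).
\]
\end{proposition}
\begin{proof}
Choose $\beta\in C^2$ vanishing on $[0,\lambda']$, with $0\le\beta''\le\lambda^{-2}$, $\beta''=\lambda^{-2}$ on $[\lambda'',2\lambda]$, and $\beta''=0$ on $[3\lambda,\infty)$. Then $\beta(h)\le h\beta'(h)\ls\lambda^{-1}h\one_{E_{\lambda'}}$. On $E_\lambda$ we have $\beta(h)\gtrsim\theta^2$ and $h\beta'(h)\gtrsim\theta h/\lambda$. Lemma~\ref{lem:coeff} gives
\[
\bar qh\beta'(h)-(\dv\bar b)\beta(h)\le(-\bar\Gamma+C\,\Gn)\,h\beta'(h).
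\]
Since $\beta(h)$ has compact support, the claim follows by integrating \eqref{renorm} over $[s_0,s]\times\R^6$ for $s\in I$.
\end{proof}

\subsection{The Riesz energy of a level set}

Put $\gamma_0=\nu-2$ if $p>3$, and $\gamma_0=\gamma$ if $p=3$. In both cases $-2<\gamma_0\le\gamma$. Define
\[
\cR(\lambda)=\sup_{R\ge1}\frac1R\int\kappa|z|^{\gamma_0}\,\one_{\{h>\lambda,\,Z\le R\}}\one_{\{h_*>\lambda,\,Z_*\le R\}}\ud v\ud v_*\ud x\ud s .
\]

\begin{proposition}\label{prop:Riesz}
We have $\cR(\lambda)\ls(N')^{1+1/p}$.
\end{proposition}
\begin{proof}
We may assume $N'>0$. Let $\eta=(1-\nu)/4$ if $p>3$, and $\eta=1$ if $p=3$. Fix $R\ge1$.

\pfstep{Step 1: Verifying \eqref{hyp}}
Let $\chi$ increase smoothly from $0$ to $1$ on $[\lambda'',\lambda]$, and let $\tilde\chi$ do so on $[\lambda',\lambda'']$, with $j$-th derivatives $O((\theta\lambda)^{-j})$ for $j=1,2$. Let $\phi$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
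\[
g=\chi(h),\qquad\phi_R=\phi(Z/R),\qquad G=\phi_Rg,\qquad\tilde g=\phi_{2R}\tilde\chi(h).
\]
Then $\tilde g=1$ on the support of $G$. Since $|\nabla\phi_R|+|\nabla\phi_{2R}|\ls1/Z$, Lemma~\ref{lem:coeff} and the definition of $N(\lambda')$ give
\begin{equation}\label{gg}
\int\kappa\big(\ab\nabla g\cdot\nabla g+\ab\nabla\tilde g\cdot\nabla\tilde g+\bar\Gamma\one_{E_{\lambda'}}\big)\ls N'.
\end{equation}
Let $\mathsf j=\ab\nabla g+\bar bg$. As $\T\phi_R=0$, equation \eqref{renorm} yields $\T G+\dv J=\mu$ with
\[
J=-\kappa\phi_R\,\mathsf j,\qquad\mu=-\kappa\nabla\phi_R\cdot\mathsf j+\kappa\phi_R\big(-\chi''(h)\,\ab\nabla h\cdot\nabla h+\bar qh\chi'(h)-g\dv\bar b\big).
\]
By Lemma~\ref{lem:coeff}, $|a\nabla g+bg|\ls|z|^{1+\gamma/2}(a\nabla g\cdot\nabla g+\Gamma g^2)^{1/2}$. The Cauchy--Schwarz inequality and \eqref{gg} then show that, for any $U\ge0$,
\begin{equation}\label{CS}
\int\kappa|\mathsf j|\,\tilde g\,U\ls(N')^{\frac12}\Big(\int\kappa f_*|z|^{2+\gamma}U^2\tilde g^2\ud v\ud v_*\ud x\ud s\Big)^{\frac12}.
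\end{equation}
By Lemma~\ref{lem:trace} and \eqref{gg}, this implies $\int|J|U\ls N'\sup_{s,x}[U]$. Next take $U=1/Z$ in \eqref{CS} and use $|z|^{2+\gamma}Z^{-2}\ls\Gamma$. This bounds the first term of $\mu$ in $L^1$ by $CN'$. The other terms of $\mu$, and the mass of $G$, are bounded by $CN'$ directly from the definition of $N(\lambda')$. So Proposition~\ref{prop:disp} applies on every subinterval of $I$, with $N=CN'$ and with $2R$ in place of $R$.

\pfstep{Step 2: Summing over scales}
Let $r$ run over $2R,R,R/2,\dots$. For $|z|\le2R$ we have $|z|^{\gamma_0}\ls\sum_rr^{\gamma_0}\one_{|z|\le r}$. Also $\int\one_{|z|\le r}GG_*\ls\|G\|_r^2$. Call $\mathcal I$ the integral in the definition of $\cR(\lambda)$.

If $p=3$, then $\kappa\le1$ and $\gamma_0=\gamma>-\frac23$. By \eqref{disp2},
\[
\mathcal I\ls N^{\frac43}\sum_rr^{1+\gamma}(R/r)^{\frac13}\ls RN^{\frac43}.
\]

If $p>3$, we also split $I$ into the intervals $I\cap\{\ell\le|s|\le2\ell\}$, with $\ell$ dyadic. On such an interval $\kappa\le\ell^{\nu-1}$, and besides \eqref{disp1} we have the trivial bound $\|G\|_r^2\le\ell r^3N$. Put $y=\ell r^2N^{-1/3}$, and note that $\log^2(2+4yR^2/r^2)\ls(R/r)^\eta\log^2(2+y)$. The pair $(\ell,r)$ thus contributes at most a constant times
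\[
\ell^{\nu-1}r^{\nu-2}\cdot\ell r^3N\Big(\frac Rr\Big)^{2\eta}\min\Big\{1,\frac{\log^2(2+y)}y\Big\}
=N^{1+\frac1p}r^{1-\nu}\Big(\frac Rr\Big)^{2\eta}y^\nu\min\Big\{1,\frac{\log^2(2+y)}y\Big\}.
\]
The sum over $\ell$ converges uniformly in $r$ because $0<\nu<1$. The sum over $r$ converges because $2\eta<1-\nu$. Hence $\mathcal I\ls R^{1-\nu}N^{1+1/p}$.
\end{proof}

\subsection{Controlling the error term}

Let $P_0(\lambda)=\int_{E_\lambda}\kappa\,\Gn$. A dyadic decomposition of the values of $h$ gives
\begin{equation}\label{PP0}
P(\lambda)\le\sum_{i\ge0}2^{i+1}P_0(2^i\lambda).
\end{equation}

\begin{proposition}\label{prop:error}
For $0<\delta\le1$,
\[
P_0(\lambda)\ls\delta N'+\delta^{-2}\lambda(N')^{1+\frac1p}+\sum_{i\ge1}2^i\lambda\,\cR(\lambda)^{\frac12}\cR(2^i\lambda)^{\frac12}.
\]
\end{proposition}
\begin{proof}
Divide the $v_*$-integral into the regions $R\le Z_*<2R$, where $R=1,2,4,\dots$. In such a region, $Z\le KZ_*$ implies
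\begin{equation}\label{near}
|z|\le4KR,\qquad\Gamma\ls R^2|z|^\gamma,\qquad|z|^\gamma\ls R^2|z|^{\gamma_0}.
\end{equation}

\pfstep{Case 1: $h_*>2\lambda$}
Where $2^i\lambda<h_*\le2^{i+1}\lambda$, \eqref{near} gives $\Gamma f_*\ls2^i\lambda R^{-6}|z|^{\gamma_0}$, and $Z,Z_*\le2KR$. The kernel $|z|^{\gamma_0}$ is positive definite. By the Cauchy--Schwarz inequality, this part contributes at most $C2^i\lambda R^{-5}\cR(\lambda)^{1/2}\cR(2^i\lambda)^{1/2}$. Now sum over $R$ and $i$.

\pfstep{Case 2: $h_*\le2\lambda$}
Let $g=\chi(h)$ as above, so that $\one_{E_\lambda}\le g\le\one_{E_{\lambda''}}$. For fixed $(s,x)$ put $E=\{v:h>\lambda'',\ Z\le8KR\}$. Since $|\nabla Z|\le\sqrt2$, we have $g\le\one_E$ on all spheres $S_\varrho$ with $\varrho\le4KR$. Use \eqref{near}, then \eqref{FK} with $\delta R^{-2}$ in place of $\delta$, and then \eqref{polar}:
\begin{align*}
\int_{Z\le KZ_*}\Gamma\one_{E_\lambda}\ud v&\ls R^2\int_0^{4KR}\varrho^{2+\gamma}M_\varrho(g^2)(v_*)\ud\varrho\\
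&\ls\delta\int a(z)\nabla g\cdot\nabla g\ud v+\delta^{-2}R^8\int_0^\infty\varrho^{2+\gamma_0}\big(M_\varrho\one_E(v_*)\big)^3\ud\varrho .
\end{align*}
Multiply by $\kappa f_*$ and integrate. By \eqref{gg}, the first term contributes $\ls\delta N'$ over all the regions together. In the second term we have $f_*\le2\lambda R^{-10}$, so by \eqref{means} it contributes $\ls\delta^{-2}\lambda R^{-1}\cR(\lambda'')$. Sum over $R$, and apply Proposition~\ref{prop:Riesz} to the levels $\lambda'<\lambda''$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:BA}}

\pfstep{Step 1: The weak $L^p$ bounds}
Take $\lambda'=\lambda/2$. The assumption on $h(s_0)$ gives $\lambda^{-1}\int_{E_{\lambda'}(s_0)}h(s_0)\ls\ep^p\lambda^{-p}$. By \eqref{BA} and Propositions~\ref{prop:energy} and \ref{prop:Riesz}, for all $\lambda>0$,
\begin{equation}\label{Nbound}
N(\lambda)\ls\ep^p\lambda^{-p},\qquad\cR(\lambda)\ls\ep^{p+1}\lambda^{-p-1}.
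\end{equation}
The series in Proposition~\ref{prop:error} and in \eqref{PP0} then converge geometrically, since $p>1$. With $\delta=\ep^{1/3}$ we obtain
\[
\lambda^pP(\lambda)\ls\delta\ep^p+\delta^{-2}\ep^{p+1}\ls\ep^{p+\frac13}.
\]
Thus $\lambda^pP(\lambda)\le\frac12\ep^p$ if $\ep_1$ is small.

\pfstep{Step 2: The $L^\infty$ bound}
Let $\Lambda=\sup_{I\times\R^6}h$, which is finite, and suppose that $\Lambda>2\sup h(s_0)$. Put
\[
\lambda_j=\Lambda\big(\tfrac34-2^{-j-2}\big),\qquad\hat\lambda_j=\tfrac12(\lambda_j+\lambda_{j+1}),\qquad y_j=\Lambda^pN(\lambda_j),\qquad j\ge0.
\]
All these levels are at least $\Lambda/2$. At such levels the initial term in Proposition~\ref{prop:energy} and the series in Proposition~\ref{prop:error} vanish, and $P\le2P_0$. Apply the first proposition to $\hat\lambda_j<\lambda_{j+1}$ and the second to $\lambda_j<\hat\lambda_j$. In both cases $\theta\sim2^{-j}$, and we get
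\[
y_{j+1}\le C\,64^j\big(\delta y_j+\delta^{-2}y_j^{1+\frac1p}\big)\qquad\text{for all }\delta\in(0,1].
\]
If $y_j\le1$, optimizing in $\delta$ gives $y_{j+1}\le2C\,64^jy_j^{1+1/(3p)}$. By \eqref{Nbound}, $y_0\ls\ep^p$. For small $\ep_1$, induction therefore yields $y_j\le64^{-3pj}y_0\to0$. Hence every slice of $E_{3\Lambda/4}$ has measure zero. Since $h$ is continuous, $h\le\frac34\Lambda$, a contradiction. \qed

\section{Putting everything together}\label{sec:everything}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first remove the assumption \eqref{BA} from Theorem~\ref{thm:BA}. Regard $\sup_\lambda\lambda^pP(\lambda)$ as a function of the right endpoint of $I$. It vanishes at $s_0$. It is Lipschitz, because $\lambda^{p-1}h\one_{E_\lambda}\le h^p$, the functions $\kappa$, $\bar\Gamma$ and $Z^3h$ are bounded, and $Z^{-3p}$ is integrable on $\R^6$. By continuity, \eqref{BA} and the conclusions of Theorem~\ref{thm:BA} hold on all of $I$ as soon as $\|h(s_0)\|_{p,\infty}\le\ep\le\ep_1$.

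Now let $f$ be any classical solution on $[0,T_*)$ with data $f_{\rm in}$, let $0<T<T_*$, and let $h=Z^{10}f$. By Lemma~\ref{lem:decay} and the continuity of $f$, we have $h(t_0)\to h(0)$ in $L^p\cap L^\infty$ as $t_0\to0$. Apply the previous paragraph on $[t_0,\min\{T,1\}]$ with $\kappa=1$, and let $t_0\to0$. For $t\le\min\{T,1\}$ this gives
\[
\|h(t)\|_{p,\infty}\ls\ep,\qquad\|h(t)\|_{L^\infty}\le2\|h(0)\|_{L^\infty}.
\]
If $T>1$, apply it once more in the variables \eqref{proj}, on $[-1,-1/T]$ and with $\kappa=|s|^{1+\gamma}$. This is allowed if $\ep_0$ is small enough. We obtain \eqref{main.bounds} on $[0,T]$, and hence on $[0,T_*)$.

In particular $\jb v^{10}f$ is bounded on $[0,T_*)\times\R^6$. The solution of Theorem~\ref{thm:local} is therefore global, and the same theorem gives its smoothness.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:weak}]
The quasi-norm $\|\cdot\|_{p,\infty}$ is equivalent to a norm. Truncation and mollification thus give continuous, compactly supported data that converge to $f_{\rm in}$ in $L^1_{\rm loc}$ and have weighted quasi-norm $\ls\ep$. Let $f_n$ be the corresponding solutions from Theorem~\ref{thm:main}.

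By \eqref{main.bounds} and H\"older's inequality, $\jb v^7f_n$ is bounded in $L^\infty_tL^{5/2}_{x,v}$. Pass to a weak limit $f$, which inherits the weak $L^p$ bound. The kernels $a(v-\cdot)\jb\cdot^{-7}$ and $(\dv a)(v-\cdot)\jb\cdot^{-7}$ lie in $L^{5/3}$, locally uniformly in $v$. So $\ab_n$ and $\dv\ab_n$ are bounded in $L^{5/2}_{\rm loc}$. By \eqref{weak}, $\T f_n$ is then a sum of $v$-derivatives of functions bounded in $L^{5/4}_{\rm loc}$.

Under these conditions the averaging lemma of \cite{DLM} shows that $\int f_n\varphi(v)\ud v$ converges strongly in $L^1_{\rm loc}$ for each $\varphi\in C_c^\infty(\R^3)$. Approximating the kernels in $L^{5/3}$ and interpolating, we find that $\ab_n\to\ab$ and $\dv\ab_n\to\dv\ab$ strongly in $L^2_{\rm loc}$. We can now pass to the limit in \eqref{weak}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
For $\alpha\ge1$, the two maps in \eqref{scaling} multiply $\|\jb{x,v}^{10}f_{\rm in}\|_{p,\infty}$ by at most $\alpha^{1-3/p}$ and $\alpha^{2+\gamma-3/p}$. If $p<p_\gamma$, one of these factors tends to $0$ as $\alpha\to\infty$. Solve with the rescaled data, and undo the scaling.
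\end{proof}

\section{Long-time asymptotics}\label{sec:long}

\begin{proof}[Proof of Theorem~\ref{thm:asymptotics}]
By \eqref{main.bounds}, $f\le4AZ^{-10}$. Change variables from $v$ to $w$ as in \eqref{w}, and use $\max\{\jb v,\jb w\}\le Z$. This gives $\int\jb v^2f\ud v\ls A\jb t^{-3}$, as well as
\[
|\ab|\ls A\jb t^{-5-\gamma}Z^2,\qquad|\dv\ab|\ls A\jb t^{-4-\gamma}Z^2 .
\]
Test the equation with $\varphi(x-tv,v)$. This function is annihilated by $\T$, and each $v$-derivative costs a factor $\jb t$. By \eqref{weak},
\[
\Big|\frac{\mathrm d}{\mathrm dt}\int f^\sharp\varphi\ud x\ud v\Big|\ls A\jb t^{-3-\gamma}\|\varphi\|_{C^2}\int Z^2f\ud x\ud v\ls\ep A\jb t^{-3-\gamma}\|\varphi\|_{C^2}.
\]
In the last step we used the first bound in \eqref{main.bounds} and $Z^{-8}\in L^1\cap L^\infty(\R^6)$. The right side is integrable in $t$ because $\gamma>-2$. Since $0\le f^\sharp\le4A\jb{x,v}^{-10}$, the functions $f^\sharp(t)$ converge weakly-$*$ in $L^\infty$ to a limit $f^\sharp_\infty$ with the same bounds. Integration from $t$ to $\infty$ gives the rate.
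\end{proof}

\end{document}
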